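# Robust covariance estimation is intractable without certifiable moments

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kothari and Steurer showed that a covariance matrix can be estimated in polynomial time despite outliers, provided the moment bounds of the distribution have sum-of-squares certificates. They predicted that the moment bounds alone would not suffice. We prove this under the randomized Exponential Time Hypothesis. For any constant fraction of outliers, no polynomial-time algorithm approximates the covariance within any constant factor, even if every marginal has nearly Gaussian moments up to any fixed order. The same reduction shows that, without outliers, sub-Gaussian confidence bounds for heavy-tailed covariance estimation cannot be attained in polynomial time. We also prove, unconditionally, that subexponential distributions need not have certifiably bounded fourth moments at any fixed proof degree. This answers a question of Diakonikolas, Hopkins, Pensia and Tiegel.

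## 1. Introduction

Throughout, $|\cdot|$ is the Euclidean norm, $\|\cdot\|$ the operator norm, $\|\cdot\|_{\rm tr}$ the trace norm, and $\|\cdot\|_p$ the $L_p$ norm of a random variable.

### 1.1 Previous results

Let $X\in\mathbb R^d$ have mean zero and covariance $\Sigma$, and suppose that
$$\|\langle X,w\rangle\|_k\le C\,\|\langle X,w\rangle\|_2\quad\text{for all }w.\tag{1}$$
Kothari and Steurer [KS] showed that, for small $\varepsilon$, an $\varepsilon$-corrupted sample determines $\Sigma$ up to a factor $1\pm O(\varepsilon^{1-2/k})$ in the Löwner order. They attain this in polynomial time when (1) has a sum-of-squares (SoS) proof. They wrote that (1) by itself "is unlikely to be enough to guarantee an efficient estimation algorithm."

**Algorithms.** Certificates are now known for Poincaré distributions [KSt], subgaussian distributions [DHPT], and log-concave distributions [Sto]. The subexponential case was asked in [DHPT]. Under (1) alone, the best known polynomial-time relative error is $O(d^{1/2-1/k}\varepsilon^{1-2/k})$, due to Hopkins and Tiegel [HT]. This is vacuous for constant $\varepsilon$.

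**Lower bounds.** Approximating the largest directional fourth moment is hard under the Exponential Time Hypothesis [BBH+], and is hard for SoS [HNW]. Under the Small-Set Expansion Hypothesis, certification remains hard when any fixed number of moments are subgaussian [HL]. These results do not rule out estimators, because an estimator need not certify anything. Hopkins and Li [HL] also give a direct reduction to an estimation problem. It concerns mean estimation under the weaker assumption of resilience, and it relies on a nonstandard "unique" version of the Small-Set Expansion Hypothesis.

**Heavy tails.** Given $m$ uncorrupted samples satisfying (1) with $k=4$, there are estimators with the Gaussian guarantee
$$\|\hat\Sigma-\Sigma\|\le O(\|\Sigma\|)\Big(\sqrt{d/m}+\sqrt{\log(1/\delta)/m}\Big)\quad\text{with probability }1-\delta\tag{2}$$
([AZ, OR], sharpening [MZ]). Whether (2) is attainable in polynomial time was asked in [CHK+, LLVZ]. The evidence for hardness in [CHK+] concerns median-of-means algorithms.

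### 1.2 New results

Let $g\sim N(0,1)$. For $k\ge4$ and $0<\eta\le1$, let $\mathcal H_{k,\eta}$ be the class of mean-zero distributions satisfying
$$\|\langle X,w\rangle\|_p\le(1+\eta)\,\|g\|_p\,\|\langle X,w\rangle\|_2\quad\text{for all }w\text{ and all }2\le p\le k.$$
By ETH we mean that, for some $\delta>0$, 3SAT on $n$ variables has no bounded-error randomized algorithm running in time $O(2^{\delta n})$.

**Theorem 1 (outliers).** Assume ETH. Fix $k$, $\eta$, $\varepsilon\in(0,1)$, $K\ge1$ and $\alpha<1/2$. Consider algorithms that receive i.i.d. samples from $(1-\varepsilon)D+\varepsilon Q$, where $D\in\mathcal H_{k,\eta}$ has covariance $\Sigma$ and $Q$ is arbitrary. Neither of the following guarantees can be achieved with probability $2/3$ in time $\mathrm{poly}(d)$:

- (a) $\Sigma/K\preceq\hat\Sigma\preceq K\Sigma$;
- (b) $\|\hat\Sigma-\Sigma\|\le\alpha\|\Sigma\|$.

The matrix $\frac12\|\Sigma\|I$ has error at most $\frac12\|\Sigma\|$. So in the worst case, an efficient algorithm cannot improve on an estimate that uses only $\|\Sigma\|$. In contrast, the statistically optimal error tends to zero with $\varepsilon$.

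**Theorem 2 (heavy tails, no outliers).** Assume ETH. Fix $k$, $\eta$, $\alpha<1/2$, $\beta>0$ and a polynomial $m=m(d)\ge d$. No polynomial-time algorithm, given $m$ i.i.d. samples from an arbitrary $D\in\mathcal H_{k,\eta}$, achieves $\|\hat\Sigma-\Sigma\|\le\alpha\|\Sigma\|$ with probability $1-e^{-\beta m}$.

This rules out (2) in polynomial time, even if $\sqrt{d/m}$ is replaced by $\mathrm{poly}(d)/\sqrt m$.

**Theorem 3 (subexponential distributions).** For all $B,\ell,\eta>0$ there is a mean-zero random vector $X$ with identity covariance such that
$$\|\langle X,w\rangle\|_p\le(\sqrt p+\eta p)\,|w|\quad\text{for all }w\text{ and all }p\ge2,\tag{3}$$
but $\mathbb E\langle X,w\rangle^4\le B$ has no degree-$\ell$ SoS proof on the unit sphere.

Moreover, under ETH, no polynomial-time algorithm that is given the fourth-moment tensor of an isotropic distribution can distinguish (3) from $\max_{|w|=1}\mathbb E\langle X,w\rangle^4>B$.

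The first assertion is unconditional. With $\eta=0$, certificates with an absolute constant do exist, by [DHPT].

**What is not proved.** We do not settle robust mean estimation under bounded moments, or whether (2) is efficiently attainable for certifiable distributions. Theorem 3 concerns certification, and we do not show that estimation is hard for subexponential distributions.

### 1.3 The idea

We encode an assignment as a product vector in a subspace $W$, following work on unentangled quantum proofs [ABD+, HM]. A satisfying assignment then gives a heavy-tailed direction. Hardness of estimation needs much more: deleting one small event must repair all directions at once. The obstacle is that near-solutions give many more heavy-tailed directions, with different bad events.

We handle this by probing the vector at many well-separated scales. Every vector in $W$ locally resembles a mixture of product states. A product state in this mixture can be far from the solution only if it is also impure. It therefore looks like the solution at small scales and like noise at large scales, with at most one exceptional scale. Averaging over scales makes the exception negligible. A single event, defined by the solution, then accounts for all heavy tails.

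The local product approximation uses the conditioning method of Brandão and Harrow [BH]. Lemma 9 adapts the separable-measurement argument of Harrow and Montanaro [HM]. Section 6 uses standard algebraic PCP techniques [BFLS, FGL+, PS, BS]. We prove the versions we need. The reductions are classical.

## 2. The reduction and its consequences

The isolation lemma of [CIKP] shows that ETH implies exponential hardness of Unique 3SAT. Combined with the sparsification lemma [IPZ], which preserves the set of solutions, this gives the following.

**Fact A.** Under ETH, for no $c>0$ is there a randomized $2^{O(N^{1-c})}$-time algorithm deciding satisfiability of 3CNFs that have $N$ clauses and at most one satisfying assignment.

**Theorem 4.** Fix $k,\eta$ and $\tau,\varepsilon\in(0,1/2)$. There is $c'>0$ with the following property. Let $\Phi$ be a 3CNF with $N$ clauses, $N$ large, and at most one satisfying assignment. From $\Phi$ one can sample, in time $\mathrm{poly}(d)$, a mean-zero distribution $P$ on $\mathbb R^d$ with covariance $I$, where $N\le d\le2^{N^{1-c'}}$, such that:

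1. If $\Phi$ is unsatisfiable, then $P\in\mathcal H_{k,\eta}$.
2. If $\Phi$ is satisfiable, then there is $D\in\mathcal H_{k,\eta}$ with
$$(1-\varepsilon)D\le P,\qquad \mathrm{KL}(P\|D)\le\varepsilon,\qquad\lambda_{\min}(\Sigma_D)\le2\tau.$$

Algorithms read samples to polynomially many bits. Our sampler has an independent nondegenerate Gaussian summand, so rounded samples can be generated with exponentially small total variation error. We ignore precision from now on.

**Proof of Theorem 1.** Run the estimator on samples from $P$ and compute $\lambda_{\min}(\hat\Sigma)$, symmetrizing $\hat\Sigma$ if necessary. In both cases $P$ is a valid contaminated distribution, and this remains true if Theorem 4 is applied with a smaller $\varepsilon$. In case 2 we also have $\Sigma_D\preceq I/(1-\varepsilon)$.

Under (a), the eigenvalue is at least $1/K$ in case 1 and at most $2\tau K$ in case 2. Under (b), it is at least $1-\alpha$ in case 1 and at most $2\tau+\alpha/(1-\varepsilon)$ in case 2. For small $\tau$ and $\varepsilon$, either guarantee decides satisfiability. This contradicts Fact A. ∎

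**Proof of Theorem 2.** Use the test for (b), with $\varepsilon\le\beta/6$. Case 1 is unchanged. In case 2, let $F$ be the event $\|\hat\Sigma-\Sigma_D\|>\alpha\|\Sigma_D\|$, over the samples and the algorithm's coins. Data processing for KL divergence gives
$$P^m(F)\le\frac{m\,\mathrm{KL}(P\|D)+\ln2}{\ln(1/D^m(F))}\le\frac{m\varepsilon+\ln2}{\beta m}\le\frac13$$
for large $d$. So the test again decides satisfiability. ∎

## 3. A subspace built from constraints

A *system* $\Psi$ is a list of individually satisfiable constraints, each on at most three Boolean variables. Write $\mathrm{viol}(x)$ for the number of constraints violated by $x$.

- $\Psi$ is *$\gamma$-unsatisfiable* if $\mathrm{viol}(x)\ge\gamma|\Psi|$ for all $x$.
- $\Psi$ is *$\gamma$-rigid* if it has a solution $x^*$ such that, for every $x$, at most $\mathrm{viol}(x)/\gamma$ constraints contain a variable on which $x$ and $x^*$ differ.

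**Lemma 5.** For every $c>0$ there is a polynomial-time map from 3CNFs $\Phi$ with $N$ clauses, $N$ large, to systems $\Psi$ with $N\le|\Psi|\le N^{1+c}$. If $\Phi$ is unsatisfiable, then $\Psi$ is $N^{-c}$-unsatisfiable. If $\Phi$ has exactly one solution, then $\Psi$ is $N^{-c}$-rigid.

The proof is in Section 6. Given $L\le|\Psi|$, we can duplicate fewer than $L$ constraints, once each, so that $L$ divides $|\Psi|$. This *padding* at worst halves $\gamma$.

### 3.1 Definition

Split $\Psi$ into $n=|\Psi|/L$ blocks of $L$ constraints, and put $r=8L$. A *label* is a pair $(\psi,a)$, where $a$ is a satisfying assignment to the variables of the constraint $\psi$. Two labels *conflict* if they give different values to some variable. In particular, distinct labels of one constraint conflict.

Identify the labels of block $i$ with distinct coordinates of $\mathbb C^r$. Let $F_i\subset\mathbb C^r$ consist of the vectors $\phi$ supported on these labels for which $\sum_a\phi(\psi,a)$ is the same for all $\psi$ in the block.

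For $T\subseteq[n]$, put $F_T=\bigotimes_{i\in T}F_i$. The space $(\mathbb C^r)^{\otimes T}\otimes(\mathbb C^r)^{\otimes T}$ has a left and a right tensor factor, or *register*, for each block in $T$. Let $\mathcal W_T$ be the subspace of tensors $w$ satisfying:

- **(W1)** $w\in F_T\otimes F_T$.
- **(W2)** For each $i\in T$, $w$ is invariant under swapping the left and right registers of block $i$.
- **(W3)** An entry of $w$ vanishes whenever one of its left indices conflicts with one of its right indices.

Let $W$ be the space of real tensors in $\mathcal W_{[n]}$. Its orthogonal projector can be computed in time $\mathrm{poly}(r^{2n})$. For an assignment $x$, define
$$u_i(x)=L^{-1/2}\sum_{(\psi,a)\text{ in block }i}\mathbf 1[x|_\psi=a]\,e_{(\psi,a)},\qquad u(x)=\bigotimes_{i=1}^nu_i(x).$$
If $x$ satisfies $\Psi$, then $u(x)\otimes u(x)$ is a unit vector in $W$.

**Lemma 6 (decoding).** Put $\theta_0=1/(1000L)$. Let $\phi_i\in F_i$, $i\in T$, be unit vectors. Suppose $|\phi_i(s)\phi_j(s')|\le\theta_0$ for all conflicting labels $s,s'$ in blocks $i,j\in T$, including $i=j$. Then some assignment $x$ satisfies all blocks in $T$.

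If, for a given $i$, the products with $j=i$ are at most $\theta$, then also $1-|\langle\phi_i,u_i(x)\rangle|^2\le224L^2\theta^2$.

*Proof.* Fix $i$. For each constraint $\psi$ in the block, choose a label $s_\psi$ maximizing $|\phi_i|$. Let $\xi$ be the largest modulus of an unchosen coordinate. Then $\xi^2\le\theta_0$.

Let $\lambda$ be the common sum in the definition of $F_i$. Then $|\phi_i(s_\psi)-\lambda|\le7\xi$, so
$$\Big|\phi_i-\lambda\sum_\psi e_{s_\psi}\Big|^2\le56L\xi^2\le0.056.$$
Hence $|\lambda|\ge0.76/\sqrt L$, and $|\phi_i(s_\psi)|\ge|\lambda|-7\xi\ge1/(2\sqrt L)$.

Since $1/(4L)>\theta_0$, no two chosen labels conflict, in the same block or in different blocks. They therefore extend to an assignment $x$. For the last claim, substitute $\xi\le2\sqrt L\,\theta$ in the display. ∎

### 3.2 Distance from the solution forces impurity

A *state* is a positive semidefinite matrix of trace one. Its *marginals* are its partial traces. For a state $\sigma$ and a unit vector $u$, we use the Fuchs–van de Graaf inequality
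$$\|\sigma-uu^*\|_{\rm tr}\le2\sqrt{1-\langle u,\sigma u\rangle}.\tag{4}$$

Suppose $\Psi$ is $\gamma$-rigid or $\gamma$-unsatisfiable, with $\gamma\le1$. In the rigid case write $u_i=u_i(x^*)$. For states $\sigma_1,\dots,\sigma_n$ on $\mathbb C^r$, define
$$\mathrm{mix}=\frac1n\sum_i(1-\|\sigma_i\|),\qquad \mathrm{err}=\frac1n\sum_i(1-\langle u_i,\sigma_iu_i\rangle).$$
In the unsatisfiable case set $\mathrm{err}=1$.

**Lemma 7.** Suppose the $\sigma_i$ with $i\in T$ are the left marginals of a state supported on $\mathcal W_T$. The other $\sigma_i$ may be arbitrary. Then
$$\mathrm{err}\le\Lambda\,(\mathrm{mix}+1-|T|/n),\qquad\text{where }\Lambda=10^7L^3/\gamma.$$

*Proof.* For $i\in T$, let $\phi_i\in F_i$ be a unit top eigenvector of $\sigma_i$, with eigenvalue $1-\beta_i$. By (W2), the right marginal of block $i$ is also $\sigma_i$. Let $T'=\{i\in T:\beta_i\le\theta_0^2/4\}$. By Markov's inequality, the fraction of blocks outside $T'$ is
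$$f\le1-|T|/n+4\,\mathrm{mix}/\theta_0^2.$$

Purify the state to a unit vector $w$. For $i,j\in T'$, obtain $w'$ from $w$ by projecting left register $i$ onto $\phi_i$ and right register $j$ onto $\phi_j$. Then $|w-w'|^2\le\beta_i+\beta_j$ and $|w'|^2\ge1/2$. By (W3), projecting these two registers onto conflicting labels $s,s'$ annihilates $w$. Applying that projection to $w'-w$ gives
$$|\phi_i(s)\phi_j(s')|^2\le2(\beta_i+\beta_j)\le\theta_0^2.$$
Lemma 6 now gives $x$ with $\mathrm{viol}(x)\le f|\Psi|$. In the unsatisfiable case $f\ge\gamma$, which proves the claim.

In the rigid case, at most a fraction $fL/\gamma$ of the blocks contain a variable on which $x$ and $x^*$ differ. For any other block $i\in T'$, Lemma 6 with $\theta^2=4\beta_i$ gives
$$\langle u_i,\sigma_iu_i\rangle\ge(1-\beta_i)\,|\langle\phi_i,u_i\rangle|^2\ge1-897L^2\beta_i.$$
Thus $\mathrm{err}\le f+fL/\gamma+897L^2\,\mathrm{mix}$, which proves the claim. ∎

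### 3.3 Local approximation by product states

For a tuple $S=(i_1,\dots,i_h)$, write $\sigma_S=\sigma_{i_1}\otimes\dots\otimes\sigma_{i_h}$, and define $u_S$ similarly. For a unit $w\in W$, let $\rho_S$ be the marginal of $ww^*$ on the left registers $S$. If $S$ has a repeated entry, let $\rho_S$ be any state.

**Lemma 8.** For every unit $w\in W$ there is a random family $\sigma=(\sigma_1,\dots,\sigma_n)$ with two properties. It always satisfies the hypothesis of Lemma 7 for some $T$ with $|T|\ge n-\sqrt n$. And for every $h$,
$$\mathbb E_{S\in[n]^h}\,\|\rho_S-\mathbb E_\sigma\,\sigma_S\|_{\rm tr}=O(h^2r^5n^{-1/4}).$$

*Proof.* We may assume $h\le n^{1/8}$ and $n$ large, since otherwise the bound is trivial.

Consider the $r^2$ unit vectors $f$ of the forms $e_a$, $(e_a+e_b)/\sqrt2$ and $(e_a+\mathrm ie_b)/\sqrt2$, with $a<b$. Let $\mathcal M$ be the measurement whose elements are the $ff^*/r^2$, together with the remainder needed to sum to $I$.

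Let $\Delta$ be a matrix on $\mathbb C^{r'}\otimes\mathbb C^r$, for any $r'$. By polarization, each of its $r^2$ blocks is a combination of at most four matrices $(I\otimes f^*)\Delta(I\otimes f)$, with coefficients of modulus at most one. Hence
$$\|\Delta\|_{\rm tr}\le4r^4\,\|(\mathrm{id}\otimes\mathcal M)\Delta\|_{\rm tr}.\tag{5}$$

Put $t_0=\lfloor\sqrt n\rfloor$. Choose distinct random blocks $j_1,\dots,j_{t_0}$ and a uniform $t\in[t_0]$. Let $O_1,O_2,\dots$ denote the outcomes of $\mathcal M$ on their left registers. Put $T=[n]\setminus\{j_1,\dots,j_{t-1}\}$, and let $\rho'$ be the state of the blocks in $T$ conditioned on $O_{<t}$. It is supported on $\mathcal W_T$, because only other registers were measured. Let $\sigma_i$, $i\in T$, be its left marginals, and put $\sigma_i=I/r$ for $i\notin T$.

Let $A$ be a random tuple of a fixed number, less than $h$, of distinct left registers avoiding $j_1,\dots,j_{t_0}$. The chain rule for mutual information and Holevo's bound give
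$$\sum_{t=1}^{t_0}I(A:O_t\mid O_{<t})=I(A:O_1,\dots,O_{t_0})\le h\ln r.$$
Quantum Pinsker's inequality and (5) then yield
$$\mathbb E\,\|\rho'_{A,j_t}-\rho'_A\otimes\sigma_{j_t}\|_{\rm tr}\le4r^4\sqrt{2h\ln r/t_0}.$$

Given $t$, $j_{<t}$ and $O_{<t}$, the tuple $(A,j_t)$ is a uniform tuple of distinct elements of $T$. Telescoping over the length of $A$ gives
$$\mathbb E\,\|\rho'_S-\sigma_S\|_{\rm tr}\le4hr^4\sqrt{2h\ln r/t_0}$$
for a uniform $h$-tuple $S$ of distinct elements of $T$.

An independent uniform $S\in[n]^h$ is such a tuple except with probability $(h^2+ht_0)/n$. When it is, the average of $\rho'_S$ over the measurement outcomes equals $\rho_S$. The triangle inequality finishes the proof. ∎

## 4. Proof of Theorem 4

### 4.1 The distribution

Define the constants
$$q=k/2,\qquad\zeta=\eta\tau/100,\qquad M=\big\lceil(4q/(\varepsilon\zeta))^q\big\rceil,\qquad R=2M/\varepsilon.$$
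Let $J$ be the least integer with $M(2/\pi)^{J/2}\le\varepsilon\sqrt\zeta/2$. For fixed $k,\eta,\tau$ we have $J=O(\log(1/\varepsilon))$.

Put $c=1/(300MJ)$. Apply Lemma 5, pad, and construct $W$ with $L=\lceil N^{2c}\rceil$. The ambient dimension is $d=r^{2n}=2^{O(N^{1-c}\log N)}$, so we may take $c'=c/2$.

Put $\kappa=\lceil N^{8c}\rceil$. There are $MJ$ *levels*, and level $l$ has size $h_l=\kappa^{3l}$. Let $h=\sum_lh_l$. As $N\to\infty$,
$$\Lambda\le\kappa,\qquad h^2r^5n^{-1/4}=o(1),\qquad\kappa h/\sqrt n=o(1).\tag{6}$$
Indeed, $\Lambda=O(N^{7c})$, $h=O(N^{24cMJ})$, $r=O(N^{2c})$ and $n=\Omega(N^{1-2c})$. All $o(1)$ terms below are uniform in the direction $w$.

For each level, independently draw a uniform tuple $S_l\in[n]^{h_l}$ and a standard Gaussian $\Gamma_l\in(\mathbb R^r)^{\otimes h_l}$. Call all this randomness $\omega$. Divide the levels into $M$ *groups* of $J$ consecutive levels. For group $b$, let $S^b$ be the concatenation of its tuples, and let $\Gamma^b$ be the tensor product of its Gaussians.

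If $S^b$ has distinct entries, let $A_b$ be the linear map that contracts the left registers $S^b$ with $\Gamma^b$. Otherwise let $A_b$ be the identity; this has probability at most $h^2/n=o(1)$. Put
$$Z(w)=\frac1M\sum_{b=1}^M|A_bw|^2,\qquad\text{so that}\quad\mathbb EZ(w)=|w|^2.$$

Let $\Pi$ be the projector onto $W$, and let $G_0,\dots,G_M$ be independent standard Gaussian vectors of the appropriate dimensions. Define $P$ as the law of
$$X=\sqrt{\frac{1-\tau}{M}}\;\Pi\sum_{b=1}^MA_b^{\mathsf T}G_b+(\sqrt\tau\,\Pi+I-\Pi)\,G_0.$$
This can be sampled in time $\mathrm{poly}(d)$. Given $\omega$, the variable $\langle X,w\rangle$ is a centered Gaussian with variance
$$V(w)=(1-\tau)Z(\Pi w)+\tau|\Pi w|^2+|w-\Pi w|^2.$$
Hence $P$ has mean zero and covariance $I$.

**A sufficient condition for membership in $\mathcal H_{k,\eta}$.** Suppose $\omega$ is given any law with the following property:
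$$\text{for each unit }w\in W\text{ there is }z(w)\in[0,1]\text{ with }\|Z(w)-z(w)\|_q\le8\zeta.\tag{7}$$
Then for every unit $w\in\mathbb R^d$, the variable $V(w)$ is within $8\zeta=0.08\eta\tau$, in $L_q$, of a constant that is at least $\tau$. Consequently $\|V(w)\|_q\le(1+\eta)\,\mathbb EV(w)$. Since
$$\|\langle X,w\rangle\|_p=\|g\|_p\,\|V(w)\|_{p/2}^{1/2},$$
the resulting law of $X$ lies in $\mathcal H_{k,\eta}$.

### 4.2 At most one level is exceptional

Let $\Gamma$ be a tensor product of $j$ independent standard Gaussian vectors. For a Hermitian matrix $\Delta$, a state $\rho$ and $p\ge1$,
$$\mathbb E|\langle\Gamma,\Delta\Gamma\rangle|\le\|\Delta\|_{\rm tr},\qquad\|\langle\Gamma,\rho\Gamma\rangle\|_p\le(2p)^j.\tag{8}$$
Both follow by diagonalizing. The first uses $\mathbb E\Gamma\Gamma^{\mathsf T}=I$. The second uses Gaussian hypercontractivity, applied to the real and imaginary parts of each eigenvector. In particular, $\|Z(w)\|_p\le(2p)^J$ for unit $w$.

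Fix a unit $w\in W$. Take $\sigma$ from Lemma 8, independent of $\omega$, and put $Y_l=\langle\Gamma_l,\sigma_{S_l}\Gamma_l\rangle$. When $S^b$ has distinct entries, $|A_bw|^2=\langle\Gamma^b,\rho_{S^b}\Gamma^b\rangle$. So Lemma 8, (6) and (8) give
$$\mathbb E_\omega\Big|Z(w)-\mathbb E_\sigma\frac1M\sum_b\prod_{l\in b}Y_l\Big|=o(1).\tag{9}$$

Now fix $\sigma$. The $Y_l$ are independent and nonnegative, with mean one. They satisfy
$$\mathbb E(Y_l-1)^2\le2\,\mathbb E\operatorname{tr}\sigma_{S_l}^2\le2\,\mathbb E\|\sigma_{S_l}\|=2(1-\mathrm{mix})^{h_l}.\tag{10}$$

In the satisfiable case, put $g_l=\langle\Gamma_l,u_{S_l}\rangle$. These are independent standard Gaussians, and they do not depend on $w$ or $\sigma$. By (4) and (8),
$$\mathbb E|Y_l-g_l^2|\le2\sqrt{h_l\,\mathrm{err}}.\tag{11}$$

Call level $l$ *low* if $h_l\,\mathrm{mix}\le\kappa^{-2}$, and *high* if $h_l\,\mathrm{mix}\ge\kappa$. Since $h_{l+1}=\kappa^3h_l$, every level after a non-low level is high. So the low levels come first, then at most one exceptional level, then the high levels.

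At a high level, (10) is $o(1)$. At a low level, Lemma 7 and (6) give
$$h_l\,\mathrm{err}\le\kappa\,(\kappa^{-2}+h/\sqrt n)=o(1),$$
so (11) is $o(1)$. In the unsatisfiable case, Lemma 7 gives $\mathrm{mix}\ge1/(2\kappa)$, so every level is high.

Define
$$Y_l'=\begin{cases}g_l^2&l\text{ low},\\1&l\text{ high},\\Y_l&\text{otherwise},\end{cases}\qquad\quad Z'_\sigma=\frac1M\sum_b\prod_{l\in b}Y'_l.$$
The pairs $(Y_l,Y_l')$ are independent, and their entries are nonnegative with mean one. Replacing one factor at a time gives
$$\mathbb E\Big|\prod_{l\in b}Y_l-\prod_{l\in b}Y_l'\Big|\le\sum_{l\in b}\mathbb E|Y_l-Y_l'|=o(1),$$
uniformly in $\sigma$. Together with (9), this shows that $Z(w)-\mathbb E_\sigma Z'_\sigma$ is $o(1)$ in $L_1$. By (8) it is bounded by $2(4q)^J$ in $L_{2q}$. Interpolation yields
$$\|Z(w)-\mathbb E_\sigma Z'_\sigma\|_q=o(1).\tag{12}$$

If $\Phi$ is unsatisfiable, then $Z'_\sigma=1$. So (7) holds with $z(w)=1$, and part 1 is proved.

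### 4.3 One event repairs all directions

Suppose $\Phi$ is satisfiable. Let $U_{b,j}$ be the product of $g_l^2$ over the first $j$ levels of group $b$, with $U_{b,0}=1$. Define
$$\mathcal G=\Big\{\text{for all }b:\ \max_{j\le J}U_{b,j}\le R\ \text{ and }\ U_{b,J}\le\zeta\Big\}.$$
Each sequence $(U_{b,j})_j$ is a nonnegative martingale of mean one, and $\mathbb E\sqrt{U_{b,J}}=(2/\pi)^{J/2}$. Doob's and Markov's inequalities give
$$\Pr(\mathcal G^c)\le M/R+M(2/\pi)^{J/2}/\sqrt\zeta\le\varepsilon.$$

Fix $w$ and $\sigma$, and consider the contribution of each group to $Z'_\sigma$.

- A group whose levels are all high contributes exactly $1/M$.
- A group whose levels are all low contributes $U_{b,J}/M$. This is at most $\zeta/M$ on $\mathcal G$.
- At most one group is of neither kind. It contributes $U_{b,j}Y/M$ for some fixed $j$, where $Y$ is $1$ or the exceptional $Y_l$.

In the last case, $Y$ is independent of $U_{b,j}$ and $\|Y\|_q\le2q$. Since $\mathbb EU_{b,j}=1$,
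$$\frac1M\|U_{b,j}Y\mathbf 1_{\mathcal G}\|_q\le\frac{2q}M\,\|U_{b,j}\mathbf 1[U_{b,j}\le R]\|_q\le\frac{2q\,R^{1-1/q}}M\le\frac{4q}{\varepsilon M^{1/q}}\le\zeta.$$

Let $z(w)$ be the expected fraction, over $\sigma$, of groups whose levels are all high. Minkowski's inequality and (12) give, for large $N$,
$$\|(Z(w)-z(w))\mathbf 1_{\mathcal G}\|_q\le3\zeta\qquad\text{for every unit }w\in W.\tag{13}$$

Put $\delta=\big(\zeta/(2(2q)^J)\big)^q$. Reweight $\omega$ by the density proportional to $\mathbf 1_{\mathcal G}+\delta\mathbf 1_{\mathcal G^c}$, and let $D$ be the resulting law of $X$. The normalizing constant lies in $[1-\varepsilon,1]$, so $(1-\varepsilon)D\le P$. It remains to check the other three properties.

*Moments.* By (13) and the bound $\|Z(w)-z(w)\|_q\le2(2q)^J$,
$$\mathbb E_D|Z(w)-z(w)|^q\le2\big((3\zeta)^q+\zeta^q\big)\le(8\zeta)^q.$$
So (7) holds, and $D\in\mathcal H_{k,\eta}$.

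*Small variance.* Let $v=u(x^*)\otimes u(x^*)\in W$. Then $|A_bv|^2=U_{b,J}$, unless $S^b$ has a repeated entry, in which case $|A_bv|^2=1$. Hence
$$\mathbb E_DZ(v)\le2(\zeta+o(1)+\delta)\le\tau,$$
and so $v^{\mathsf T}\Sigma_Dv\le2\tau$.

*Divergence.* By data processing,
$$\mathrm{KL}(P\|D)\le\Pr(\mathcal G^c)\ln(1/\delta)=O_{k,\eta,\tau}(\varepsilon\log(1/\varepsilon)).$$
This tends to zero with $\varepsilon$. Running the construction with a sufficiently small constant in place of $\varepsilon$ gives all the assertions of part 2. ∎

## 5. Proof of Theorem 3

We now need to control all moments, which requires an exponentially strong form of soundness.

**Lemma 9.** There is an absolute $c_0>0$ with the following property. If $\Psi$ is $\gamma$-unsatisfiable, then every $w\in W$, viewed as a matrix between its left and right registers, satisfies
$$\|w\|^2\le\exp(-c_0\gamma|\Psi|/L^5)\,|w|^2.$$

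*Proof.* Let $\Pi_T$ be the projector onto $\mathcal W_T$. Let $\mathrm{val}(T)$ be the maximum of $|\Pi_T(a\otimes b)|^2$ over complex unit vectors $a$ on the left registers and $b$ on the right registers. By (W1), we may take maximizers $a,b\in F_T$.

A *test* is one of the following projectors:

- the projector onto the symmetric subspace of the two registers of a block in $T$;
- $I-e_se_s^*\otimes e_{s'}e_{s'}^*$, for conflicting labels on a left and a right register in $T$.

Each test fixes $\mathcal W_T$ and involves at most two blocks. On those blocks it has the form $E=\sum_tf_tf_t^*\otimes f'_tf_t'^*$, where the $f_t$ are left vectors and the $f'_t$ are right vectors. This is clear for the second kind. The first kind is a positive multiple of the average of $ff^*\otimes ff^*$ over complex unit vectors $f$.

Put $\nu=\theta_0^4/25$, and suppose $|T|>(1-\gamma)n$. We claim that some test has expectation at most $1-\nu$ on $a\otimes b$.

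Suppose not. Let $\rho_i$ and $\sigma_i$ be the marginals of $a$ and $b$. The first kind of test gives $\operatorname{tr}\rho_i\sigma_i\ge1-2\nu$. A unit top eigenvector $\phi_i\in F_i$ of $\rho_i$ therefore satisfies
$$\langle\phi_i,\rho_i\phi_i\rangle\ge1-2\nu,\qquad\langle\phi_i,\sigma_i\phi_i\rangle\ge1-4\nu.$$
By (4), the diagonal entries of $\rho_i$ and $\sigma_i$ are within $2\sqrt\nu$ of those of $\phi_i\phi_i^*$. For conflicting labels, the second kind of test now gives
$$|\phi_i(s)\phi_j(s')|^2\le\nu+4\sqrt\nu\le\theta_0^2.$$
Lemma 6 yields an assignment violating fewer than $\gamma|\Psi|$ constraints. This contradiction proves the claim.

Take such a test $E$, and remove its blocks from $T$ to get $T'$. Then $\Pi_T\preceq E\otimes\Pi_{T'}$. Let $a_t$ and $b_t$ be the contractions of $a$ with $f_t$ and of $b$ with $f'_t$. We obtain
$$\mathrm{val}(T)\le\sum_t|\Pi_{T'}(a_t\otimes b_t)|^2\le\mathrm{val}(T')\sum_t|a_t|^2|b_t|^2\le(1-\nu)\,\mathrm{val}(T').$$
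Starting from $T=[n]$, this step can be repeated at least $\gamma n/2$ times. So $\mathrm{val}([n])\le e^{-\nu\gamma n/2}$. Finally, $\|w\|^2\le\mathrm{val}([n])\,|w|^2$. ∎

### 5.1 The distribution

Fix $J$ with $2^J>B$. Let $L\ge1/\gamma$ be an integer that is large in terms of $J$ and $\eta$. Put $L_j=L^{7^{J-j}}$ for $1\le j\le J$. Assume that $L_1$ divides $|\Psi|$ and that $|\Psi|\ge L_1^7$.

Let $W_j\subset\mathbb R^{m_j}\otimes\mathbb R^{m_j}$ be the subspace for block size $L_j$, where $m_j=(8L_j)^{|\Psi|/L_j}$. Let $\Pi$ be the projector onto $W_1\otimes\dots\otimes W_J$. Take the following independent vectors:

- $\Gamma_j$, uniform on the sphere of radius $\sqrt{m_j}$ in the $j$th left space;
- $G$, a standard Gaussian in the tensor product of all the right spaces;
- $G'$, a standard Gaussian in the whole space.

Define
$$X_0=\Gamma_1\otimes\dots\otimes\Gamma_J\otimes G,\qquad X=\Pi X_0+(I-\Pi)G'.$$
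Both have mean zero and covariance $I$. For a product vector $w=\bigotimes_j(a_j\otimes b_j)$,
$$\mathbb E\langle X_0,w\rangle^4=B_0|w|^4,\qquad B_0=3\prod_j\frac{3m_j}{m_j+2}>B.\tag{14}$$

### 5.2 Unsatisfiability implies (3)

Suppose $\Psi$ is $\gamma$-unsatisfiable. By Lemma 9, unit vectors of $W_j$ have squared operator norm at most $\delta_j=\exp(-c_0|\Psi|/L_j^6)$. For large $L$,
$$\ln(m_1\cdots m_{j-1})\le J|\Psi|\,\frac{\ln(8L_j^7)}{L_j^7}\le\frac{c_0|\Psi|}{2L_j^6}.$$
Therefore $\delta_j\,m_1\cdots m_{j-1}\le e^{-c_0L/2}$.

Let $w$ be a unit vector in $W_1\otimes\dots\otimes W_J$. Let $w_j$ be its contraction with $\Gamma_1,\dots,\Gamma_j$, and put $R_j=|w_j|$. Then $R_0=1$ and $R_j\le\sqrt{m_1\cdots m_j}$.

View $w_{j-1}$ as a linear map $A$ from the $j$th left space to all its other factors. Its Frobenius norm is $R_{j-1}$. Each slice of $w_{j-1}$, obtained by fixing all indices outside the $j$th left and right spaces, lies in $W_j$. Summing over slices gives $\|A\|^2\le\delta_jR_{j-1}^2$.

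For $p\ge2$ and a standard Gaussian vector $\mathbf g$, Gaussian concentration gives
$$\big\|\,|A\mathbf g|\,\big\|_p\le\|A\|_F+C\sqrt p\,\|A\|.$$
The same bound holds for $\Gamma_j$, because $\mathbf g$ is distributed as $\Gamma_j$ times an independent scalar whose $L_p$ norm is at least one. Conditioning on the earlier $\Gamma$'s, we get
$$\|R_j\|_p\le(1+C\sqrt{p\delta_j})\,\|R_{j-1}\|_p\le\|R_{j-1}\|_p+C\sqrt p\,e^{-c_0L/4}.$$
So $\|R_J\|_p\le1+\eta\sqrt p$ for large $L$.

Now let $w$ be an arbitrary unit vector. Given the $\Gamma_j$, the variable $\langle X,w\rangle$ is a centered Gaussian with variance $|\Pi w|^2R_J^2+|w-\Pi w|^2$, where $R_J$ refers to the unit vector along $\Pi w$. Hence
$$\|\langle X,w\rangle\|_p\le\|g\|_p\,(1+\eta\sqrt p)\le\sqrt p+\eta p.$$

### 5.3 No SoS certificate

Write $\mathrm{viol}_\psi$ for the indicator that the constraint $\psi$ is violated.

**Fact B** (Grigoriev [Gri], Schoenebeck [Sch]). There is $c_1>0$ with the following property. There are arbitrarily large $\frac13$-unsatisfiable 3XOR systems $\Psi$ admitting a linear functional $\tilde{\mathbb E}$ on functions of degree at most $c_1|\Psi|$ on the Boolean cube, such that
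$$\tilde{\mathbb E}1=1,\qquad\tilde{\mathbb E}f^2\ge0,\qquad\tilde{\mathbb E}[f\cdot\mathrm{viol}_\psi]=0.$$
The last two hold whenever $2\deg f$, respectively $\deg f+3$, is at most $c_1|\Psi|$.

We may assume $\ell\ge4$. Take $L$ to be a constant that is also large in terms of $\ell/c_1$. Take a sufficiently large system from Fact B and pad it, so that $\gamma=1/6$. Then $X$ satisfies (3).

Let $v(x)=\bigotimes_j\big(u^{(j)}(x)\otimes u^{(j)}(x)\big)$, where $u^{(j)}$ is the encoding with block size $L_j$. Its coordinates have degree at most
$$6\sum_j|\Psi|/L_j\le12|\Psi|/L.$$

Write $\equiv$ for equality modulo combinations of multiples of the $\mathrm{viol}_\psi$. For every assignment $x$,
$$\sum_{a\text{ satisfying }\psi}\mathbf 1[x|_\psi=a]=1-\mathrm{viol}_\psi(x).$$
It follows that $|v|^2\equiv1$, and that the equal-sum equations in (W1) hold modulo the violations. The support conditions in (W1), and the conditions (W2) and (W3), hold identically. These linear equations, imposed in each factor $j$, define $W_1\otimes\dots\otimes W_J$. Hence $\Pi v\equiv v$. By (14),
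$$\mathbb E_X\langle X,v(x)\rangle^4\equiv\mathbb E_{X_0}\langle X_0,v(x)\rangle^4=B_0|v(x)|^4\equiv B_0.$$

A degree-$\ell$ proof on the sphere would be an identity
$$B-\mathbb E\langle X,w\rangle^4=\sum_if_i(w)^2+f_0(w)(|w|^2-1)$$
with every term of degree at most $\ell$. Substitute $w=v(x)$. All the resulting terms, and all the congruences above, have degree $O(\ell|\Psi|/L)$. This is within the range of Fact B. Applying $\tilde{\mathbb E}$ gives $B\ge B_0$, a contradiction.

### 5.4 Hardness under ETH

Apply Lemma 5 with $c=7^{-J}/4$. Take $L=\lceil N^{2c}\rceil$ and pad. The conditions of Section 5.1 hold for large $N$, and the dimension is $d=2^{O(N^{1-c}\log N)}$. The fourth-moment tensor of $X$ can be computed in time $\mathrm{poly}(d)$ from $\Pi$ and the explicit moments of Gaussian and spherical vectors.

If $\Phi$ is unsatisfiable, then (3) holds. If $\Phi$ is satisfiable, then $v(x^*)$ is a unit vector fixed by $\Pi$, and its fourth moment is $B_0>B$. Fact A completes the proof of Theorem 3. ∎

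## 6. Proof of Lemma 5

**Lemma 10.** Let $p$ be prime, and let $D_1,\dots,D_\mu\le p/(4\mu)$ be positive integers. For $f:\mathbb F_p^\mu\to\mathbb F_p$, call a line in coordinate direction $i$ *bad* if the restriction of $f$ to it does not have degree less than $D_i$. Let $\beta$ be the sum over $i$ of the fraction of bad lines in direction $i$.

If $\beta\le2^{-\mu}/(10p)$, then $f$ is within relative distance $4\beta$ of a polynomial whose degree in each variable $z_i$ is less than $D_i$.

*Proof.* First suppose that such a polynomial lies at distance $\Delta\le1/2$ from $f$. On a good line, the disagreement set is empty or has density at least $1-1/(4\mu)$. The Efron–Stein inequality for its indicator gives
$$\Delta(1-\Delta)\le\beta+\Delta/4.$$
Hence $\Delta\le4\beta$.

It remains to find a polynomial within distance $1/2$. We use induction on $\mu$. If $\mu=1$, then $\beta=0$.

For $\mu>1$, at least $p/2\ge D_\mu$ of the hyperplanes $z_\mu=a$ have parameter at most $2\beta$. By induction, $f$ is within distance $8\beta$ of a suitable polynomial on each of them. Interpolate through $D_\mu$ of these polynomials. The result agrees with $f$ on every good line in direction $\mu$ that avoids their errors. Its distance from $f$ is therefore at most $\beta+8\beta D_\mu\le1/2$. ∎

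Fix an integer $\mu>10/c$. Implicit constants below depend on $\mu$. Put $h=3\lceil N^{1/\mu}\rceil$, choose a prime $p\in[24\mu h,48\mu h]$, and let $H=\{0,\dots,h-1\}\subset\mathbb F_p$.

**Step 1: equations along lines.** Place the literal occurrences of $\Phi$ at distinct points of $H^\mu$, with the three occurrences of each clause on one line in direction 1. Let $\pi$ be the permutation that cycles through the occurrences of each variable and fixes the unused points.

We can compute a factorization $\pi=\pi_1\circ\dots\circ\pi_{2\mu-1}$ in which each $\pi_t$ changes only one fixed coordinate. This is Clos–Beneš routing. König's edge-colouring theorem factors a permutation of $H\times H^{\mu-1}$ into three, of which the outer two change only the first coordinate and the middle one preserves it. One then applies induction to the middle factor.

Introduce unknown functions $f_0,\dots,f_{2\mu-2}:H^\mu\to\mathbb F_p$, and write $f_{2\mu-1}=f_0$. Impose the following families of equations:

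- $f_t(z)=f_{t-1}(\pi_tz)$, for each $1\le t\le2\mu-1$;
- $f_0(z)(f_0(z)-1)=0$;
- $f_0(z)=0$ at unused points;
- for each clause, the product of the negations of its three literals is zero, where $f_0$ supplies the values of the variables.

Solutions correspond bijectively to satisfying assignments of $\Phi$. Each of the $O(\mu)$ families says that some expression $E(z)$ vanishes on $H^\mu$. Here $E$ is a product of at most three factors of the form
$$a(z)+\sum_t\sum_{y\in H}a_{t,y}(z)\,f_t(z^{i\leftarrow y}).$$
The coefficient functions are known, the direction $i$ is fixed for the family, and $z^{i\leftarrow y}$ is $z$ with coordinate $i$ replaced by $y$.

**Step 2: polynomial identities.** Extend all the functions to polynomials of individual degree less than $h$. Each $E$ then has individual degree less than $6h$. By successive division, $E$ vanishes on $H^\mu$ if and only if
$$E(z)=\sum_{j=1}^\mu Q_j(z)\prod_{y\in H}(z_j-y)\tag{15}$$
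for some $Q_j$ of degree less than $h$ in $z_1,\dots,z_{j-1}$, less than $5h$ in $z_j$, and less than $6h$ in the later variables. These $Q_j$ are unique.

Consider tables on $\mathbb F_p^\mu$ for all the $f_t$ and, for each family, all the $Q_j$. Test every table's degree bound on every coordinate line, and test every identity (15) at every point. There are $O(p^\mu)$ tests. Each reads $O(p)$ entries, and each entry is read by $O(p)$ tests.

Suppose the tables fail $s$ tests, with $s\le p^{\mu-3}$. For large $N$, Lemma 10 lets us correct each table to a polynomial of the required degrees by changing at most $4ps$ entries. The corrected tables fail $O(p^2s)<p^\mu/2$ identity tests. Both sides of (15) have total degree less than $6\mu h\le p/4$, so by the Schwartz–Zippel lemma every identity holds. Thus the corrected tables encode a solution of $\Phi$. We conclude:

- If $\Phi$ is unsatisfiable, then $s>p^{\mu-3}$.
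- If $\Phi$ has a unique solution, then the tables differ from its encoding in $O(p^3s)$ entries. For $s>p^{\mu-3}$ this is trivial.

**Step 3: Boolean constraints.** Write the table entries in binary. Implement each test by a circuit with at most $p^3$ gates of fan-in two, which also rejects strings that do not encode field elements. Add a variable and a consistency constraint for each gate, and require each output to be 1. This is the system $\Psi$, and
$$N\le p^\mu\le|\Psi|=O(p^{\mu+3}).$$

Suppose an assignment violates $s$ constraints. It has $O(ps)$ invalid entries. Reading these as zero gives tables that fail at most $s$ tests. If $\Phi$ is unsatisfiable, then $s=\Omega(p^{-6}|\Psi|)$.

If $\Phi$ has a unique solution, let $x^*$ be its encoding together with the resulting gate values. Then $O(p^3s)$ entries differ from those of $x^*$. So $O(p^4s)$ tests either read such an entry or contain a violated constraint. In every other test, all variables agree with $x^*$. Therefore $O(p^7s)$ constraints contain a variable that differs from $x^*$.

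Since $p=O(N^{1/\mu})$ and $\mu>10/c$, Lemma 5 follows. ∎
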